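\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}{Remark}

\newcommand{\G}{\mathcal G}
\newcommand{\val}{\textnormal{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Parallel Repetition for Three-Message Quantum Proofs\\ with Two Entangled Provers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a game in which two entangled provers exchange three quantum messages with a verifier: the provers speak first, the verifier replies, and the provers answer. We prove that for every $\gamma\in(0,1]$ and every $n$, any strategy for $n$ parallel copies of $\G$ satisfies
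\[
\Pr\big[\text{at least }(\val(\G)+\gamma)n\text{ copies are won}\big]\le \exp\big(-c_\gamma\, n/\log^3 d\big).
\]
Here $d$ is the dimension of the verifier's system, messages included, and $c_\gamma>0$ depends only on $\gamma$. The bound holds even if the provers may exchange $c_\gamma n/\log^3d$ qubits. To our knowledge, it was open whether parallel repetition drives the value of every such game with $\val(\G)<1$ to zero, at any rate.

The theorem gives exponential decay for:
\begin{enumerate}
\item All extended nonlocal games \cite{JMRW16}, with arbitrary questions and winning measurements.
\item All two-prover proof systems in the three-message normal form of \cite{KKMV09}.
\item All one-round two-player games with classical or quantum messages. For classical messages, this is a different proof of the results of \cite{OAI26a,OAI26b}, with a worse rate.
\end{enumerate}
\end{abstract}

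\tableofcontents

\section{Introduction}

In a three-message game $\G$, two provers, Alice and Bob, prepare an entangled state and send parts of it to a verifier. The verifier processes what he receives, keeps a quantum register, and returns one register to each prover. The provers act on their registers separately and send them back. The verifier then measures everything he holds to decide whether they win. The value $\val(\G)$ is the supremum of the winning probability over finite-dimensional strategies. In the $n$-fold parallel repetition $\G^{\otimes n}$, the provers face $n$ independent verifiers at once and must convince all of them. Each prover may process all $n$ messages jointly. Formal definitions appear in Section~\ref{sec:games}.

Three messages are a natural format for quantum proofs. With one prover, Kitaev and Watrous \cite{KW00} showed that every protocol can be compressed to three messages, and that the value is then exactly multiplicative under repetition. Kempe, Kobayashi, Matsumoto and Vidick \cite{KKMV09} extended the compression to entangled provers, without changing their number. To reduce the error, however, they had to add either rounds or a fresh set of provers for each copy. This leaves the question of whether the same two provers suffice.

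For one-round games with classical messages the answer is known. Raz \cite{Raz98} proved exponential decay against classical players, and Rao \cite{Rao11} proved concentration of the number of wins. Against entangled players, exponential decay was first shown for special classes of games \cite{CSUU08,JPY14,DSV15,BVY17}, and polynomial decay in general \cite{Yue16}. Exponential decay and a threshold theorem for all such games were obtained recently \cite{OAI26a,OAI26b}. See \cite{Jai26} for the subsequent improvements by Song and by Jain.

Much less has been published about quantum verifiers. Chung, Wu and Yuen \cite{CWY15} allow quantum answers when the questions are classical and independent. For rank-one quantum games, the value is not multiplicative \cite{CJPP15}. Among games where the provers speak first, the best understood are the monogamy-of-entanglement games \cite{TFKW13}, whose repetition underlies security proofs for key distribution, position verification and unclonable encryption. The bounds for these games \cite{TFKW13,JMRW16,ES26} use the fact that both provers must guess the outcome of the verifier's measurement.

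The methods for classical messages meet two obstacles in general three-message games. First, they rely on the independence of the $n$ question pairs, whereas here the $n$ verifiers hold a joint state chosen by the provers. Second, they have the players prepare a state that each of them can approximately describe. Here the required state is entangled with a register that neither prover can touch. In this paper we give a proof that avoids both requirements.

\subsection{Our Results}

The \emph{dimension} of a game is the total dimension of the verifier's private register and the two message registers. We always take it to be at least $2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\G$ be a three-message game of dimension $d$, let $\gamma\in(0,1]$, and put
\[
c=\frac{\exp(-C\gamma^{-12})}{\log^3 d}.
\]
For every $n$, every strategy for $\G^{\otimes n}$ that uses at most $cn$ qubits of communication between the provers satisfies
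\[
\Pr\big[\text{at least }(\val(\G)+\gamma)n\text{ coordinates are won}\big]\le e^{-cn}.
\]
\end{theorem}

Taking $\gamma=1-\val(\G)$ gives parallel repetition in its usual form.

\begin{corollary}
If $\val(\G)<1$, then there is $c=c(\G)>0$ such that $\val(\G^{\otimes n})\le e^{-cn}$ for all $n$.
\end{corollary}

\begin{remark}
We comment on the scope of the theorem.
\begin{enumerate}
\item The threshold $\val(\G)$ is sharp, because independent play wins a $\val(\G)-\gamma$ fraction of the coordinates with probability tending to $1$.
\item The dependence on $\gamma$ is far worse than the polynomial dependence known for classical messages. The theorem is therefore not useful for inverse-polynomial gaps.
\item The provers may share any finite-dimensional state, and the bound does not depend on its size. We do not treat commuting-operator strategies.
\item Bhattacharyya, Man\v{c}inska and Zhao \cite{BMZ26} report that quantum interaction can superactivate cheating under repetition. For the value considered here one always has $\val(\G^{\otimes n})\le\val(\G)$, since provers with unrestricted entanglement can simulate the extra copies.
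\end{enumerate}
\end{remark}

\subsection{Special Cases}

\paragraph{Extended nonlocal games.} In these games \cite{JMRW16}, the players give a quantum register to a referee, receive classical questions $(x,y)$, and return classical answers $(a,b)$. The referee then applies a measurement depending on $(x,y,a,b)$ to his register. This is a three-message game whose first message is the referee's register. Hence Theorem~\ref{thm:main} applies to every question distribution and every family of measurements.

\paragraph{Quantum multi-prover proofs.} Take a two-prover three-message proof system with a polynomial-time verifier, constant completeness $a$, and constant soundness $b<a$. Here $\log d$ is polynomial in the input length. Run polynomially many copies in parallel, and accept if at least an $(a+b)/2$ fraction accept. By Hoeffding's inequality and Theorem~\ref{thm:main}, both errors become exponentially small. The honest provers just repeat their original strategy, and a public-coin protocol remains public-coin.

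\paragraph{One-round games.} A verifier who ignores the first message plays a one-round game. This covers rank-one quantum games and ordinary nonlocal games.

\subsection{Organization}

Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:convert} and~\ref{sec:chain} develop two tools about tripartite states, and can be read in either order. Section~\ref{sec:games} defines the games, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{Overview}\label{sec:overview}

As in \cite{Raz98}, we turn a strategy that does too well on $\G^{\otimes n}$ into a strategy that beats $\val(\G)$ on one copy. Let $R_1,\dots,R_n$ be the verifiers' private registers, and let $A,B$ be the provers' systems.

\subsection{Soft Checks}

Each coordinate imposes two conditions. The state before the provers' move must be one that the verifier could have produced, and the state after it must be accepted. We do not condition on these events. We multiply the amplitude by a factor slightly below $1$ for each violated condition, and normalize the resulting operator $O$ to have norm $1$.

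Let $\psi,\psi'$ be a top pair of singular vectors of $O$, so that $O\psi=\psi'$ and $O^*\psi'=\psi$. (Optimal starting states play a similar role in quantum rewinding; see \cite{KKMV09}.) In a typical coordinate, $\psi$ is nearly a legal starting state. On average, $\psi'$ is accepted with probability above $\val(\G)$.

To embed one copy of $\G$ in coordinate $i$, we give $R_{<i}$ to Alice and $R_{>i}$ to Bob, as in direct sum arguments for quantum information cost \cite{Tou15}. It remains to show that, for most $i$, the provers can turn $\psi$ into $\psi'$ without communicating.

\subsection{A Chain Rule}

We first prove something weaker: for most $i$, Alice has a channel taking her joint state with $R_i$ in $\psi$ close to the corresponding state in $\psi'$. Since the checks are soft, $O$ is essentially a combination of product operators whose coefficients sum to $e^{\ell}$, with $\ell\ll n$. Pass to $N$ copies of the whole system, where $N\to\infty$. For each $i$ where no good channel exists, duality provides filters that barely move $\psi^{\otimes N}$ and $\psi'^{\otimes N}$, but shrink every product operator by a factor $e^{-\Omega(N)}$. These factors multiply over $i$. The filters cannot shrink $O^{\otimes N}$ itself, because it is a contraction that maps one unit vector exactly to the other. So few coordinates are bad. Smoothing on tensor powers has been used before to prove entropic chain rules \cite{FFRS20}.

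\subsection{From Channels to Local Operations}

A channel leaves an environment register $M$ with Alice, and to reach $\psi'$ it must be moved to Bob. The same argument applied to $O^*$ shows that the channel is nearly reversible. This forces the conditional mutual information $I(R_i:M\mid BR_{>i})$ to be small.

When this quantity is zero, $M$ can be moved by embezzlement \cite{vDH03}, using the structure of exact Markov chains; see \cite{ABJNT21}. We prove an approximate version with no dependence on dimension. The construction couples operators to Gaussian matrices acting between the levels of an embezzling state. This device is adapted from proofs of the operator space Grothendieck inequality \cite{PS02,HM08,RV14}. Those proofs lose a constant factor, which we avoid by taking polar parts.

\section{Preliminaries}\label{sec:prelim}

All Hilbert spaces are finite-dimensional, and identity tensor factors are usually omitted. A \emph{contraction} is a linear map of operator norm at most $1$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. For a unit vector $\psi$, we write $\psi_{RA}$ for its reduced state on $R\otimes A$. We use $\log$ for base $2$, while the entropy $S$ is measured with $\ln$.

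\subsection{Entropy and Distance}

Let $S(R|A)=S(RA)-S(A)$. A channel on $A$ cannot decrease $S(R|A)$. For a pure state on $R\otimes A\otimes B$, we have $S(R|B)=-S(R|A)$.

\begin{fact}[{\cite[Lemma 2]{Win16}}]\label{fact:cont}
If $\frac12\|\rho-\rho'\|_1\le x\le1$, then $|S(R|A)_\rho-S(R|A)_{\rho'}|\le 2x\ln\dim R+2\sqrt x$.
\end{fact}

\begin{fact}[Uhlmann and Fuchs--van de Graaf; see \cite{Wat18}]\label{fact:uhl}
Let $\phi\in H\otimes B$ and $\phi'\in H\otimes B'$ be unit vectors with $\frac12\|\phi_H-\phi'_H\|_1\le\delta$. Then $\|K\phi-\phi'\|\le\sqrt{2\delta}$ for some contraction $K:B\to B'$.
\end{fact}

\subsection{Comparing Tripartite States}

Let $\psi\in R\otimes A\otimes B$ and $\psi'\in R\otimes A'\otimes B'$ be unit vectors. The first notion below is a quantum version of Le Cam's deficiency.

\begin{definition}(Deficiency)
We set
\[
\Delta(\psi\to\psi')=\min_\Lambda\ \tfrac12\big\|(\mathrm{id}_R\otimes\Lambda)(\psi_{RA})-\psi'_{RA'}\big\|_1,
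\]
where $\Lambda$ ranges over channels from $A$ to $A'$.
\end{definition}

\begin{definition}(Local Conversion)\label{def:conv}
The vector $\psi$ is \emph{$\epsilon$-convertible} to $\psi'$ if there are a unit vector $\xi\in E_A\otimes E_B$ and contractions $K_A:A\otimes E_A\to A'\otimes E_A$ and $K_B:B\otimes E_B\to B'\otimes E_B$ with
\[
\|(K_A\otimes K_B)(\psi\otimes\xi)-\psi'\otimes\xi\|\le\epsilon.
\]
\end{definition}

\section{Approximate Markov Chains and Local Conversions}\label{sec:convert}

Our first tool says that small deficiency in both directions gives a local conversion.

\begin{proposition}\label{prop:convert}
There is an absolute constant $C_2$ such that the following holds for $\epsilon\in(0,1)$ and $d\ge2$. Suppose that $\dim R\le d$ and
\[
\Delta(\psi\to\psi'),\ \Delta(\psi'\to\psi)\ \le\ \delta:=\frac{\exp(-C_2\epsilon^{-12})}{\log d}.
\]
Then $\psi$ is $\epsilon$-convertible to $\psi'$.
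\end{proposition}

The proposition rests on the next lemma. The quantity $\eta$ in it equals $I(R:M\mid B)$.

\begin{lemma}\label{lem:move}(Moving a Register)
There is an absolute constant $C_1$ such that the following holds for $\epsilon\in(0,1)$. Let $\phi\in R\otimes A\otimes M\otimes B$ be a unit vector with
\[
\eta:=S(R|A)_\phi+S(R|B)_\phi\le\exp(-C_1\epsilon^{-12}).
\]
Then $\phi$, with $M$ held by Alice, is $\epsilon$-convertible to $\phi$, with $M$ held by Bob.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:convert}]
Let $\Lambda,\Lambda'$ attain the two deficiencies, and put $\rho=\psi_{RA}$. Then $\frac12\|\Lambda'\Lambda(\rho)-\rho\|_1\le2\delta$. Let $V:A\to A'\otimes M$ be a Stinespring isometry of $\Lambda$, and set $\phi=V\psi$. By Fact~\ref{fact:cont},
\begin{align*}
S(R|A')_\phi+S(R|B)_\phi&=S(R|A')_{\Lambda(\rho)}-S(R|A)_\rho\\
&\le S(R|A)_{\Lambda'\Lambda(\rho)}-S(R|A)_\rho\le4\delta\log d+3\sqrt\delta.
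\end{align*}
Choose $C_2$ large enough that this is at most $\exp(-C_1(\epsilon/2)^{-12})$ and that $\sqrt{2\delta}\le\epsilon/2$. Alice applies $V$, and the provers move $M$ to Bob by Lemma~\ref{lem:move}, with error $\epsilon/2$. Since $\frac12\|\phi_{RA'}-\psi'_{RA'}\|_1\le\delta$, Bob can finish with the contraction $M\otimes B\to B'$ from Fact~\ref{fact:uhl}.
\end{proof}

We now prove Lemma~\ref{lem:move}. Set
\[
m=\lceil(12/\epsilon)^6\rceil,\qquad \tau=\ln(1+1/m),
\]
so that $\frac1{2m}\le\tau\le\frac14$ and $6\tau^{1/6}\le\epsilon/2$.

Enlarge the spaces so that $\dim R=\dim M$ and $\dim A=\dim B$. This is harmless, since the provers can embed and compress their spaces by local contractions. For a generic vector, the marginals on $RA$, $RB$, $AM$ and $BM$ are then invertible, and hence so are those on $A$ and $B$. The quantity $\eta$ is continuous in $\phi$, and moving $\phi$ by a distance $x$ changes the conversion error by at most $2x$. So, for $C_1$ large enough, it suffices to show that the error $6\tau^{1/6}$ is achievable under the assumptions
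\begin{equation}\label{eq:assume}
\text{these six marginals of $\phi$ are invertible}\qquad\text{and}\qquad\eta\le e^{-2\pi/\tau^2}.
\end{equation}

\subsection{Spectral Windows}

Define positive definite operators on $R\otimes A\otimes B$ by
\[
D_0=\phi_A\otimes\phi_{RB}^{-1},\qquad D_1=\phi_{RA}\otimes\phi_B^{-1}.
\]
They satisfy $D_1\le D_0$ by Lemma~\ref{lem:lkh}, and $\langle\phi,(\ln D_0-\ln D_1)\phi\rangle=\eta$. We show that their spectral projections act almost identically on $\phi$. The proof uses the resolvent method familiar from the stability of data processing \cite{CV20}. Write $I_v=[v,v+\tau)$.

\begin{lemma}\label{lem:window}
$\displaystyle\int_{\mathbb R}\big\|\ind_{I_v}(\ln D_0)\phi-\ind_{I_v}(\ln D_1)\phi\big\|^2\,\frac{dv}\tau\le7\tau.$
\end{lemma}

\begin{proof}
Let $w(t)=\|D_0^{it}\phi-D_1^{it}\phi\|^2\le4$. For a function $h$, let $Z_h(v)=h(\ln D_1-v)-h(\ln D_0-v)$. If $h$ is bounded and integrable, the Fourier transform of $v\mapsto Z_h(v)\phi$ is $\hat h(t)(D_1^{it}-D_0^{it})\phi$, where $\hat h(t)=\int h(x)e^{-itx}dx$. Plancherel's theorem gives
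\begin{equation}\label{eq:planch}
\int\|Z_h(v)\phi\|^2dv=\frac1{2\pi}\int|\hat h(t)|^2w(t)\,dt.
\end{equation}

First take $h(x)=1/(1+e^x)$. This function is not integrable, but $Z_h$ decays exponentially and $Z_h'=-Z_{h'}$. The logistic density $-h'$ has Fourier transform $\pi t/\sinh\pi t$, so \eqref{eq:planch} holds with $|\hat h(t)|=\pi/|\sinh\pi t|$. Writing $s=e^v$, we have
\[
Z_h(v)=s(s+D_1)^{-1}-s(s+D_0)^{-1}.
\]
Since $D_1\le D_0$, we get $0\le Z_h(v)\le1$ and hence $Z_h(v)^2\le Z_h(v)$. Also $\int Z_h(v)\,dv=\ln D_0-\ln D_1$. So the left side of \eqref{eq:planch} is at most $\eta$. With $T=\tau^{-2}$, assumption \eqref{eq:assume} gives
\[
\frac1{2\pi}\int_{-T}^Tw(t)\,dt\le\frac{\sinh^2\pi T}{\pi^2}\,\eta\le1.
\]

Next take $h=\ind_{[0,\tau)}$, for which $|\hat h(t)|^2\le\min(\tau^2,4/t^2)$. By \eqref{eq:planch}, the integral in the statement is at most
\[
\frac1\tau\Big(\tau^2+\frac1{2\pi}\int_{|t|>T}\frac{16}{t^2}\,dt\Big)=\tau+\frac{16}{\pi}\tau\le7\tau.\qedhere
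\]
\end{proof}

\subsection{A Doubly Stochastic Family}

We pass to matrices by identifying $\ket a\ket b$ with $\ket a\bra b$. An operator $K_A\otimes K_B$ then acts as $F\mapsto K_AFK_B^{\mathsf T}$. Write $\phi=\sum_{r,k}\ket r_R\ket k_M\,F_{rk}$ with $F_{rk}:B\to A$. The vector $\phi$ is described, before and after the move, by the tuples
\[
F_r=\sum_kF_{rk}\otimes\ket k:\ B\to A\otimes M,\qquad F'_r=\sum_kF_{rk}\otimes\bra k:\ B\otimes M\to A.
\]
We suppress the index $r$; for example, $\|XF-F'Y\|^2$ means $\sum_r\|XF_r-F'_rY\|_2^2$. Put
\[
\rho=\sum_rF_rF_r^*=\phi_{AM},\quad\rho'=\sum_rF'_rF_r'^*=\phi_A,\quad
\sigma=\sum_rF_r^*F_r=\phi_B^{\mathsf T},\quad\sigma'=\sum_rF_r'^*F'_r=\phi_{BM}^{\mathsf T}.
\]

\begin{lemma}\label{lem:family}
There are finitely many operators $X_j:A\otimes M\to A$ and $Y_j:B\to B\otimes M$, and integers $b_j$, such that with $\lambda_j=e^{\tau b_j}$,
\begin{gather}
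\sum_jX_j^*X_j=1,\qquad\sum_j\lambda_j^{-1}X_jX_j^*=1,\label{eq:ds}\\
\sum_j\|X_jF-F'Y_j\|^2\le7\tau,\qquad\sum_j\lambda_j^{-1}\|X_j^*F'-\lambda_jFY_j^*\|^2\le13\tau.\label{eq:inter}
\end{gather}
\end{lemma}

\begin{proof}
Start from $x_k=1_A\otimes\bra k$ and $y_k=1_B\otimes\ket k$, which satisfy $x_kF_r=F_{rk}=F'_ry_k$. Split them into finitely many frequencies $u\in\mathbb R$:
\[
\rho'^{\,it}x_k\rho^{-it}=\sum_ue^{itu}x_{k,u},\qquad\sigma'^{\,it}y_k\sigma^{-it}=\sum_ue^{itu}y_{k,u}.
\]
Thus $\rho'x_{k,u}=e^ux_{k,u}\rho$ and $\sigma'y_{k,u}=e^uy_{k,u}\sigma$. Let $x_k^v$ and $y_k^v$ be the sums of the components with $u\in I_v$.

By the Schmidt decomposition, $\phi_{AM}^{-it}\phi=\phi_{RB}^{-it}\phi$ and $\phi_{BM}^{it}\phi=\phi_{RA}^{it}\phi$. Hence the matrices $\rho'^{\,it}x_k\rho^{-it}F_r$ are the $(r,k)$ components of $D_0^{it}\phi$, and the matrices $F'_r\sigma'^{\,it}y_k\sigma^{-it}$ are those of $D_1^{it}\phi$. Comparing frequencies, we obtain
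\begin{equation}\label{eq:ident}
(x_k^vF_r)_{r,k}=\ind_{I_v}(\ln D_0)\phi,\qquad(F'_ry_k^v)_{r,k}=\ind_{I_v}(\ln D_1)\phi.
\end{equation}

Let $\kappa=(e^\tau-1)/\tau\in[1,e^\tau]$. We claim that
\begin{equation}\label{eq:cont-ds}
\int\sum_k(x_k^v)^*x_k^v\,\frac{dv}\tau=1,\qquad\int e^{-v}\sum_kx_k^v(x_k^v)^*\,\frac{dv}\tau=\kappa\cdot1.
\end{equation}
We have $\sum_kx_k^*x_k=1$. The operators $\hat x_k=\rho'^{-1/2}x_k\rho^{1/2}=\sum_ue^{-u/2}x_{k,u}$ satisfy $\sum_k\hat x_k\hat x_k^*=1$, because $\tr_M\rho=\rho'$. Conjugate these identities by $\rho^{it}$ and $\rho'^{\,it}$ respectively, and compare frequencies. It follows that both
\[
\sum_k\sum_{u-u'=a}x_{k,u'}^*x_{k,u}\qquad\text{and}\qquad\sum_k\sum_{u-u'=a}e^{-(u+u')/2}x_{k,u}x_{k,u'}^*
\]
equal $1$ for $a=0$ and vanish for $a\ne0$. Now $\int\ind[u,u'\in I_v]\,dv/\tau$ is a function of $u-u'$ with value $1$ at zero. Likewise, $\int e^{-v}\ind[u,u'\in I_v]\,dv/\tau$ is $e^{-(u+u')/2}$ times a function of $u-u'$ with value $\kappa$ at zero. This proves \eqref{eq:cont-ds}.

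For each $v$, let $p_v$ be the distribution on the floor and ceiling of $(v+\ln\kappa)/\tau$ for which $\sum_bp_v(b)e^{-\tau b}=e^{-v}/\kappa$. Give the triples $(k,v,b)$ the measure $p_v(b)\,dv/\tau$. Discarding those with $x_k^v=0$ and $y_k^v=0$, the triple $(x_k^v,y_k^v,b)$ takes finitely many values, each on a set of finite measure. For each value, multiply both operators by the square root of that measure, and call the result $(X_j,Y_j,b_j)$.

Then \eqref{eq:ds} follows from \eqref{eq:cont-ds}. The first bound in \eqref{eq:inter} follows from \eqref{eq:ident} and Lemma~\ref{lem:window}. Equation \eqref{eq:ident} also gives $\sum_j\|X_jF\|^2=\sum_j\|F'Y_j\|^2=1$.

Every frequency $u$ occurring in $X_j$ or $Y_j$ satisfies $|u-\tau b_j|\le2\tau$. Distinct frequencies are orthogonal in the quadratic forms below, so
\begin{align*}
\|X_j^*F'\|^2&=\tr(X_j^*\rho'X_j)\le e^{2\tau}\lambda_j\tr(X_j\rho X_j^*)=e^{2\tau}\lambda_j\|X_jF\|^2,\\
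\|FY_j^*\|^2&=\tr(Y_j\sigma Y_j^*)\le e^{2\tau}\lambda_j^{-1}\tr(Y_j^*\sigma'Y_j)=e^{2\tau}\lambda_j^{-1}\|F'Y_j\|^2.
\end{align*}
By cyclicity of the trace, $\langle X_j^*F',FY_j^*\rangle=\langle F'Y_j,X_jF\rangle$. Expanding the squares, the second sum in \eqref{eq:inter} therefore exceeds the first by at most $2(e^{2\tau}-1)\le6\tau$.
\end{proof}

\subsection{Rounding with Gaussian Matrices}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
Let $L,N$ be large integers. For $s\in[L]$, put $m_s=Nm^{L-s}(m+1)^s$, so that $m_{s+b_j}/m_s=\lambda_j$. Let $E_A=E_B=\bigoplus_{s}\C^{m_s}$, and call the summands \emph{levels}. The shared vector $\xi$ is given by the matrix $\Xi=\bigoplus_s(Lm_s)^{-1/2}\,1_{m_s}$. Write $\widetilde F=F\otimes\Xi$ and $\widetilde F'=F'\otimes\Xi$.

Whenever $s$ and $s+b_j$ both lie in $[L]$, let $G_{j,s}$ be a matrix from level $s$ to level $s+b_j$. All entries of all these matrices are independent standard complex Gaussians. Define
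\[
X=\sum_{j,s}m_{s+b_j}^{-1/2}\,X_j\otimes G_{j,s},\qquad Y=\sum_{j,s}m_s^{-1/2}\,Y_j\otimes G_{j,s}.
\]
Since $\E\|G_{j,s}\|_2^2=m_sm_{s+b_j}$, independence and \eqref{eq:inter} give
\begin{equation}\label{eq:gauss}
\begin{aligned}
\E\|X\widetilde F-\widetilde F'Y\|^2&=\frac1L\sum_{j,s}\|X_jF-F'Y_j\|^2\le7\tau,\\
\E\|X^*\widetilde F'-\widetilde FY^*\|^2&=\frac1L\sum_{j,s}\lambda_j^{-1}\|X_j^*F'-\lambda_jFY_j^*\|^2\le13\tau.
\end{aligned}
\end{equation}

\emph{Small singular values are rare.} Let $\nu$ be the expected spectral distribution of $XX^*$ in the state $\rho'\otimes\Xi^2$, and let $\theta=\tau^{1/3}$. We claim that $\nu([0,\theta^2])\le\theta$ for suitable $L$ and $N$.

Cut each $G_{j,s}$ into $N\times N$ blocks. This gives $X=N^{-1/2}\sum_lz_l\otimes g_l$, where the $g_l$ are independent square Gaussian matrices and the $z_l$ do not depend on $N$. Let $\beta=\max_j|b_j|$. Each $z_l$ maps one level to a level at distance at most $\beta$. By \eqref{eq:ds}, the sums $\sum_lz_l^*z_l$ and $\sum_lz_lz_l^*$ are at most $1$, and they equal $1$ on the levels $\beta<s\le L-\beta$.

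By Fact~\ref{fact:wick}, as $N\to\infty$ the $p$-th moment of $\nu$ tends to a sum over the non-crossing pairings of $[2p]$. A pairing contributes the expectation of
\[
\sum z_{l_1}z_{l_2}^*\cdots z_{l_{2p-1}}z_{l_{2p}}^*,
\]
summed over indices that agree on each pair, in a state giving weight $1/L$ to every level. A non-crossing pairing always has an adjacent pair. Removing such pairs one at a time shows that this operator is the identity on each level farther than $(2p+1)\beta$ from both ends. On the remaining levels its norm is at most $1$, because the maps $T\mapsto\sum_lz_lTz_l^*$ and $T\mapsto\sum_lz_l^*Tz_l$ are norm-decreasing. So each contribution tends to $1$ as $L\to\infty$. Along a suitable sequence $(L,N)$, the measure $\nu$ therefore converges to the Marchenko--Pastur law. That law gives $[0,\theta^2]$ mass at most $2\theta/\pi<\theta$, which proves the claim.

\emph{Taking polar parts.} Let $f(x)=\max(-1,\min(1,x/\theta))$. Since $f$ is odd and bounded by $1$, there are contractions $K,J$ with
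\[
f\begin{pmatrix}0&X^*\\X&0\end{pmatrix}=\begin{pmatrix}0&K^*\\K&0\end{pmatrix},\qquad
f\begin{pmatrix}0&Y^*\\Y&0\end{pmatrix}=\begin{pmatrix}0&J^*\\J&0\end{pmatrix}.
\]
Apply Lemma~\ref{lem:lip} to these two Hermitian matrices and to $\widetilde F_r\oplus\widetilde F'_r$, and sum over $r$. By \eqref{eq:gauss}, the upper right block satisfies $\E\|K^*\widetilde F'-\widetilde FJ^*\|^2\le20\tau/\theta^2$. Moreover $KK^*=\min(1,XX^*/\theta^2)$, so the claim gives $\E\|(1-KK^*)\widetilde F'\|^2\le\theta$. Hence
\[
\E\|K\widetilde FJ^*-\widetilde F'\|\le\E\|\widetilde FJ^*-K^*\widetilde F'\|+\E\|(1-KK^*)\widetilde F'\|\le\frac{\sqrt{20\tau}}\theta+\sqrt\theta\le6\tau^{1/6}.
\]
Fix Gaussian matrices that achieve this bound, and take $K_A=K$ and $K_B=(J^*)^{\mathsf T}$.
\end{proof}

\section{A Chain Rule for Deficiencies}\label{sec:chain}

Let $\psi,\psi'\in R_1\otimes\dots\otimes R_n\otimes A\otimes B$ be unit vectors. The \emph{$i$-th split} regards them as tripartite vectors with reference $R_i$, with Alice holding $AR_{<i}$, and with Bob holding $BR_{>i}$. We write $\Delta_i(\psi\to\psi')$ for the deficiency in this split.

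\begin{definition}(Cost)
A \emph{product term} on $N$ copies of the system is an operator $u_1\otimes\dots\otimes u_n\otimes X\otimes Y$. Here $X,Y$ are unitaries on $A^{\otimes N},B^{\otimes N}$, and each $u_i$ is a tensor product of $N$ unitaries on $R_i$. The weight $\wt(u_i)$ counts the factors of $u_i$ that differ from the identity, and the weight of the term is $\sum_i\wt(u_i)$.

An operator $O$ on one copy has \emph{cost at most $\ell$} if for each $N$ there are product terms $O_k$ and scalars $a_k$ such that
\[
\sum_k|a_k|\,2^{\wt(O_k)/2}\le e^{\ell N},\qquad\text{and}\qquad\Big\|O^{\otimes N}-\sum_ka_kO_k\Big\|\to0\ \text{ as }N\to\infty.
\]
\end{definition}

If $O$ has cost at most $\ell$, then so does $O^*$. In this section, $o(\cdot)$ refers to $N\to\infty$ with all spaces and vectors fixed.

\begin{proposition}\label{prop:chain}(Chain Rule)
If a contraction $O$ of cost at most $\ell$ satisfies $O\psi=\psi'$, then
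\[
\sum_{i=1}^n\Delta_i(\psi\to\psi')^2\le4\ell.
\]
\end{proposition}

We deduce this by applying the following lemma once for each coordinate.

\begin{lemma}\label{lem:step}
Let $\psi,\psi'\in R\otimes A\otimes B$ be unit vectors, and let $\Delta=\Delta(\psi\to\psi')$. For each $N$ there are contractions $\Pi$ on $A^{\otimes N}$ and $\Pi'$ on $(R\otimes A)^{\otimes N}$ such that:
\begin{enumerate}
\item $\|\Pi\psi^{\otimes N}-\psi^{\otimes N}\|=o(1)$ and $\|\Pi'\psi'^{\otimes N}-\psi'^{\otimes N}\|=o(1)$.
\item For every operator $X$ on $A^{\otimes N}$ and every tensor product $u$ of $N$ unitaries on $R$,
\[
\|\Pi'(u\otimes X)\Pi\,\psi^{\otimes N}\|^2\le2^{\wt(u)}\exp\big(-N\Delta^2/2+3N^{2/3}\big)\,\|X\psi^{\otimes N}\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Write $\Delta_i=\Delta_i(\psi\to\psi')$. Lemma~\ref{lem:step}, applied to the $i$-th split, gives $\Pi_i$ acting on the copies of $AR_{<i}$ and $\Pi'_i$ acting on the copies of $AR_{\le i}$. For an operator $T$ on $N$ copies, define the vector
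\[
\Phi(T)=\Pi'_n\cdots\Pi'_1\,T\,\Pi_1\cdots\Pi_n\,\psi^{\otimes N}.
\]
The operators $\Pi_i$, $\Pi_i'$ and $O^{\otimes N}$ are contractions, and $O^{\otimes N}\psi^{\otimes N}=\psi'^{\otimes N}$. So item~1 gives $\|\Phi(O^{\otimes N})\|=1-o(1)$.

Now let $T=u_1\otimes\dots\otimes u_n\otimes X\otimes Y$ be a product term. The factor $Y$ commutes with all the filters, and $u_i$ commutes with $\Pi_j$ and $\Pi'_j$ for $j<i$. Therefore $\Phi(T)=YX_n\psi^{\otimes N}$, where
\[
X_0=X,\qquad X_i=\Pi'_i(u_i\otimes X_{i-1})\Pi_i.
\]
The operator $X_{i-1}$ acts only on the copies of $AR_{<i}$, so item~2 applies at every step. It gives
\[
\|\Phi(T)\|\le2^{\wt(T)/2}\exp\Big(-\frac N4\sum_i\Delta_i^2+\frac32nN^{2/3}\Big).
\]
Summing over the expansion of $O^{\otimes N}$, we get $1-o(1)\le\exp\big(\ell N-\frac N4\sum_i\Delta_i^2+o(N)\big)$. Letting $N\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
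By the minimax theorem, there is an operator $0\le T\le1$ on $R\otimes A$ such that
\[
p'-p=\Delta,\qquad\text{where}\quad p'=\tr(T\psi'_{RA}),\quad p=\max_\Lambda\tr\big(T\,(\mathrm{id}\otimes\Lambda)(\psi_{RA})\big).
\]
In terms of Kraus operators, $p$ is the maximum of $\sum_k\|T^{1/2}X_k\psi\|^2$ subject to $\sum_kX_k^*X_k=1$. This is a semidefinite program in the Choi matrix of $\Lambda$. By strong duality (see \cite{KRS09}), there is $\Gamma_0\ge0$ on $A$ with $\tr\Gamma_0=p$ and
\[
\|T^{1/2}X\psi\|^2\le\tr(X\Gamma_0X^*)\qquad\text{for every operator $X$ on $A$.}
\]

Put $Z=1+\Delta T$ and $\Gamma=\psi_A+\Delta\Gamma_0$. Then $\|Z^{1/2}X\psi\|^2\le\tr(X\Gamma X^*)$. For any unitary $u$ on $R$, we also have $\|Z^{1/2}(u\otimes X)\psi\|^2\le2\|X\psi\|^2\le2\tr(X\Gamma X^*)$. Inequalities between positive semidefinite quadratic forms are preserved by tensor products. So for $u$ and $X$ as in item~2,
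\begin{equation}\label{eq:tensor}
\big\|(Z^{1/2})^{\otimes N}(u\otimes X)\psi^{\otimes N}\big\|^2\le2^{\wt(u)}\tr(X\Gamma^{\otimes N}X^*).
\end{equation}

Let $z=\tr(\psi'_{RA}\ln Z)$, $g=\tr(\psi_A\ln\Gamma)$ and $h=S(\psi_A)$. The number $g$ is finite because $\Gamma\ge\psi_A$. Concavity of the logarithm and nonnegativity of relative entropy give
\[
z\ge p'\ln(1+\Delta)\ge\Delta p'-\Delta^2/2,\qquad g+h\le\ln\tr\Gamma\le\Delta p.
\]
Thus $g+h-z\le-\Delta^2/2$. With $a=N^{2/3}$, define the spectral projections
\[
\Pi'=\ind\big[Z^{\otimes N}\ge e^{Nz-a}\big],\qquad
\Pi^{(1)}=\ind\big[\psi_A^{\otimes N}\ge e^{-Nh-a}\big],\qquad
\Pi^{(2)}=\ind\big[\Gamma^{\otimes N}\le e^{Ng+a}\big],
\]
and let $\Pi=\Pi^{(1)}\Pi^{(2)}$. On the relevant vector, each projection fails only if a sum of $N$ bounded i.i.d.\ variables deviates from its mean by more than $a$. Chebyshev's inequality gives item~1. Furthermore,
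\[
\Pi'\le e^{-Nz+a}Z^{\otimes N},\qquad
\Pi\,\Gamma^{\otimes N}\Pi^*\le e^{Ng+a}\,\Pi^{(1)}\le e^{N(g+h)+2a}\,\psi_A^{\otimes N}.
\]
Item~2 follows from these two bounds and \eqref{eq:tensor}, applied to $X\Pi$ in place of $X$.
\end{proof}

\section{Three-Message Games}\label{sec:games}

\begin{definition}(Game and Value)
A three-message game is a pair $\G=(P,W)$ of orthogonal projections on a space $R\otimes Q_A\otimes Q_B$ of dimension $d$. A strategy consists of spaces $A$ and $B$ having $Q_A$ and $Q_B$ as respective tensor factors, a unit vector $\chi\in R\otimes A\otimes B$ with $P\chi=\chi$, and unitaries $U_A$ on $A$ and $U_B$ on $B$. The value is
\[
\val(\G)=\sup\ \|W(U_A\otimes U_B)\chi\|^2,
\]
where the supremum is over all strategies.
\end{definition}

This captures the three-turn protocols of \cite{KKMV09}. There the verifier's private register $R$ starts in $\ket0$, he applies unitaries $V_1$ and $V_2$ after the provers' two turns, and he accepts according to a projection $\Pi_{\rm acc}$. Take $P=V_1(\ket0\bra0\otimes1)V_1^*$ and $W=V_2^*\Pi_{\rm acc}V_2$. The provers' shared state is arbitrary, so the states that can occur after $V_1$ are exactly those fixed by $P$.

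\begin{fact}\label{fact:contr}
For all contractions $K_A$ on $A$ and $K_B$ on $B$, and every vector $\chi$,
\[
\|W(K_A\otimes K_B)P\chi\|\le\sqrt{\val(\G)}\,\|\chi\|.
\]
\end{fact}

Indeed, each contraction is a block of a unitary that uses one more private qubit.

\begin{definition}(Repetition and Communication)
The repeated game is $\G^{\otimes n}=(P^{\otimes n},W^{\otimes n})$. We write $R_i,P_i,W_i$ for the objects in coordinate $i$. The set of coordinates won is obtained by measuring the commuting projections $W_1,\dots,W_n$ on the final state.

In a strategy with $q$ qubits of communication, $U_A\otimes U_B$ is replaced by a product $U$ of local unitaries and at most $q$ gates that swap a qubit of $A$ with a qubit of $B$.
\end{definition}

\section{Parallel Repetition for Three-Message Games}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Write $v=\val(\G)$. We may assume $v+\gamma\le1$, since otherwise the event in the theorem is empty. The parameters are
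\[
\epsilon=\frac\gamma{20},\qquad\delta=\frac{\exp(-C_2\epsilon^{-12})}{\log d},\qquad t=\frac{\epsilon\delta^2}{64\log d},\qquad c_0=\gamma\epsilon^2t.
\]
For a large absolute constant $C$ we have $c\le c_0$, so it suffices to prove the theorem with $c_0$ in place of $c$.

Suppose that a strategy $(\chi,U)$ with $q\le c_0n$ qubits of communication wins at least $(v+\gamma)n$ coordinates with probability greater than $e^{-c_0n}$. Define
\[
H_0=\sum_{i=1}^n(1-P_i),\qquad H_1=\sum_{i=1}^n(1-W_i),\qquad O=\frac1\alpha\,e^{-\epsilon^2tH_1}\,U\,e^{-tH_0},
\]
where $\alpha>0$ is chosen so that $\|O\|=1$. Fix unit vectors $\psi,\psi'$ with $O\psi=\psi'$ and $O^*\psi'=\psi$. We need two lemmas about these objects.

\begin{lemma}\label{lem:energy}
We have $\alpha\ge e^{-tn}$, and
\[
\frac1n\sum_i\|(1-P_i)\psi\|^2\le\epsilon^2,\qquad\frac1n\sum_i\|W_i\psi'\|^2\ge v+\frac\gamma2.
\]
\end{lemma}

\begin{lemma}\label{lem:cost}
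The operator $O$ has cost at most $8tn\log d$.
\end{lemma}

\subsection{Embedding One Copy of the Game}

We first derive the theorem from the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:cost}, Proposition~\ref{prop:chain} applies to both $O$ and $O^*$. It gives
\[
\frac1n\sum_i\big(\Delta_i(\psi\to\psi')^2+\Delta_i(\psi'\to\psi)^2\big)\le64\,t\log d=\epsilon\delta^2.
\]
Call $i$ \emph{good} if both deficiencies are at most $\delta$. All but an $\epsilon$ fraction of the coordinates are good.

Fix a good $i$. By Proposition~\ref{prop:convert}, $\psi$ is $\epsilon$-convertible to $\psi'$ in the $i$-th split. Let $\xi,K_A,K_B$ be as in Definition~\ref{def:conv}. Regard coordinate $i$ as a single copy of $\G$, in which Alice holds $AR_{<i}E_A$ and Bob holds $BR_{>i}E_B$. Then Fact~\ref{fact:contr} gives
\[
\|W_i\psi'\|\le\|W_i(K_A\otimes K_B)(\psi\otimes\xi)\|+\epsilon\le\sqrt v+\|(1-P_i)\psi\|+\epsilon.
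\]
Since $\|W_i\psi'\|+\sqrt v\le2$, it follows that $\|W_i\psi'\|^2\le v+2\|(1-P_i)\psi\|+2\epsilon$.

Average over $i$, using the bound $1$ for coordinates that are not good. By Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality,
\[
v+\frac\gamma2\le\frac1n\sum_i\|W_i\psi'\|^2\le v+2\epsilon+2\epsilon+\epsilon=v+\frac\gamma4,
\]
which is a contradiction.
\end{proof}

\subsection{Analysis of the Singular Vectors}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
We have $H_0\chi=0$. In the state $U\chi$, the observable $H_1$ is at most $(1-v-\gamma)n$ with probability at least $e^{-c_0n}$. Hence
\[
\alpha\ge\|e^{-\epsilon^2tH_1}U\chi\|\ge e^{-c_0n/2}\,e^{-\epsilon^2t(1-v-\gamma)n}.
\]
By the choice of $c_0$, this says that
\begin{equation}\label{eq:alpha}
\ln(1/\alpha)\le\epsilon^2t\,(1-v-\gamma/2)\,n.
\end{equation}
In particular $\alpha\ge e^{-tn}$. The equations $O\psi=\psi'$ and $O^*\psi'=\psi$ can be rewritten as
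\[
\alpha\,e^{\epsilon^2tH_1}\psi'=Ue^{-tH_0}\psi,\qquad\alpha\,e^{tH_0}\psi=U^*e^{-\epsilon^2tH_1}\psi'.
\]
Both right sides have norm at most $1$. By Jensen's inequality, $\epsilon^2t\langle\psi',H_1\psi'\rangle$ and $t\langle\psi,H_0\psi\rangle$ are therefore at most $\ln(1/\alpha)$. Substituting \eqref{eq:alpha} gives the two bounds.
\end{proof}

\subsection{Analysis of the Cost}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
For a projection $P$, we have $e^{-t(1-P)}=e^{-t}\cdot1+(1-e^{-t})P$. Therefore
\[
O^{\otimes N}=\alpha^{-N}\,\E_{I,J}\big[W_J\,U^{\otimes N}P_I\big].
\]
Here $I,J\subseteq[n]\times[N]$ are independent random sets, each containing every element independently with probability at most $t$. The operators $P_I$ and $W_J$ are the products of the corresponding projections.

Since $\E\,e^{|I|+|J|}\le(1+(e-1)t)^{2nN}\le e^{4tnN}$, the event $|I|+|J|>6tnN$ has probability at most $e^{-2tnN}$. Its contribution to $O^{\otimes N}$ has norm at most $\alpha^{-N}e^{-2tnN}\le e^{-tnN}$, which tends to zero. We discard it.

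Expand $P$ and $W$ in products of Weyl unitaries on $R$, $Q_A$ and $Q_B$. Each has $d^2$ coefficients, whose squared moduli sum to at most $1$, so their moduli sum to at most $d$. A qubit swap is half the sum of four products of Pauli matrices. Hence $U$ is a combination of products of local unitaries, with coefficients of total modulus at most $2^q\le2^{tn}$.

Multiplying out, the remaining part of $O^{\otimes N}$ is a combination $\sum_ka_kO_k$ of product terms of weight at most $6tnN$. It satisfies
\[
\sum_k|a_k|\,2^{\wt(O_k)/2}\le e^{tnN}\cdot d^{6tnN}\cdot2^{tnN}\cdot2^{3tnN}\le\exp(8tnN\log d),
\]
where the last step uses $\log d\ge1$ and $1+10\ln2<8$.
\end{proof}

\appendix
\section{Some Auxiliary Facts}

The first inequality is due to Lin, Kim and Hsieh \cite{LKH23}. We include a short proof.

\begin{lemma}\label{lem:lkh}
If $\rho_{RA}$ and $\sigma_{RB}$ are positive definite, then $\rho_{RA}\otimes\sigma_B^{-1}\le\rho_A\otimes\sigma_{RB}^{-1}$.
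\end{lemma}

\begin{proof}
Let $F=\rho_{RA}^{1/2}\rho_A^{-1/2}$ and $G=\sigma_B^{-1/2}\sigma_{RB}^{1/2}$. The claim is equivalent to $\|FG\|\le1$. In a basis of $R$, the blocks $F_{ab}$ act on $A$ and the blocks $G_{bc}$ act on $B$, so they commute. They satisfy $\sum_{a,b}F_{ab}^*F_{ab}=1$ and $\sum_{b,c}G_{bc}G_{bc}^*=1$. For vectors $x=(x_c)$ and $y=(y_a)$, the Cauchy--Schwarz inequality gives
\[
|\langle y,FGx\rangle|=\Big|\sum_{a,b,c}\langle G_{bc}^*y_a,F_{ab}x_c\rangle\Big|\le\|y\|\,\|x\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lip}
Let $H,H'$ be Hermitian matrices, and let $f:\mathbb R\to\mathbb R$ be $(1/\theta)$-Lipschitz. Then every matrix $F$ of the appropriate size satisfies $\|f(H)F-Ff(H')\|_2\le\theta^{-1}\|HF-FH'\|_2$.
\end{lemma}

\begin{proof}
In eigenbases of $H$ and $H'$, the two matrices have entries $(f(h_a)-f(h'_b))F_{ab}$ and $(h_a-h'_b)F_{ab}$.
\end{proof}

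\begin{fact}[\cite{Voi91}; see also \cite{NS06}]\label{fact:wick}
Let $g_1,g_2,\dots$ be independent $N\times N$ matrices with independent standard complex Gaussian entries. As $N\to\infty$,
\[
N^{-p-1}\,\E\tr\big(g_{l_1}g_{l_2}^*\cdots g_{l_{2p-1}}g_{l_{2p}}^*\big)
\]
tends to the number of non-crossing pairings of $[2p]$ in which paired positions have equal indices. The total number of non-crossing pairings of $[2p]$ is the $p$-th moment of the Marchenko--Pastur law, which has density $\frac1{2\pi}\sqrt{(4-x)/x}$ on $(0,4]$.
\end{fact}

\end{document}
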